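# The Kohno–Drinfeld theorem at an irregular singularity of arbitrary order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the monodromy of the quantized Jimbo–Miwa–Ueno system with one irregular pole of any order $p+1\ge3$ and any number of simple poles. The result holds for every simple Lie algebra and every irrational level. The Stokes multipliers satisfy a $2p$-periodic system of $q$-Serre and $q$-boson relations, and they act irreducibly on the basic spaces of irregular conformal blocks. The wild mapping class group acts by $R$-matrices and Lusztig-type braid symmetries.

## 1. Introduction

### 1.1 Known results

The Knizhnik–Zamolodchikov (KZ) connection quantizes the isomonodromy equations for simple poles. The Kohno–Drinfeld theorem computes its monodromy by $R$-matrices [Ko, Dr, KL]. At a pole of order $p+1$, the irregular type gives further deformation parameters [JMU]. The fundamental group of the parameter space, the *wild mapping class group* [DRT], then contains the braid group of $\mathfrak g$. The problem is to compute the monodromy of this larger group.

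For $p=1$ the new equations form the Casimir connection. Boalch [Bo] computed the semiclassical monodromy. Toledano Laredo [TL] proved, for formal $\hbar$, that the monodromy is the quantum Weyl group action. See also [AT, TX].

For $p\ge2$ the following is known.

- Xu [Xu] proved exchange relations for quantum Stokes matrices, for $\mathfrak{gl}_n$, formal $\hbar$ and a fixed irregular type. He asked how these matrices vary with the irregular type.
- Flat connections in the irregular times were constructed in special cases in [JNS, Re]. Sun [Su] recently constructed one for all $\mathfrak g$, using Wakimoto modules.
- Gu, Haghighat and Putrov [GHP] studied the monodromy in the positions of the poles.

To my knowledge, no Kohno–Drinfeld theorem in the irregular times was known for $p\ge2$. We prove one for all $p\geq 2$ and all $\mathfrak g$.

### 1.2 The connection

Let $\mathfrak g$ be simple, with Cartan subalgebra $\mathfrak h$, weight lattice $P$ and $a_{ij}=\langle\alpha_j,\alpha_i^\vee\rangle$. Normalize the invariant form so that short roots have square length 2, and identify $\mathfrak h=\mathfrak h^*$. Let $\Omega$ be the Casimir tensor, and choose root vectors with $(e_\alpha,e_{-\alpha})=1$. A Weyl chamber $C$ has positive roots $R_C$ with half-sum $\rho_C$. The dominant chamber is $C_+$, and $\alpha_{i^*}=-w_0\alpha_i$. All $\mathfrak g$-modules are finite-dimensional. Fix
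$$p\ge2,\qquad \hbar\in\mathbb C\setminus\mathbb Q,\qquad q^a=e^{\pi\mathrm i\hbar a},\qquad q_i=q^{(\alpha_i,\alpha_i)/2}.$$

Let $\mathbb B$ be the space of irregular types $Q=\sum_{k=1}^pQ_kz^k$, with $Q_k\in\mathfrak h$ and $u=pQ_p$ regular. Put $\mathfrak j=t\mathfrak g[t]/t^{p+1}\mathfrak g[t]$. Define $L(z)\in\mathfrak g\otimes\mathfrak j[z]$ by
$$(x,L(z))=-\hbar\sum_{k=1}^p(xt^k)z^{k-1}.$$
Let $\mathcal F_C$ be the $\mathfrak j$-module generated by a vector $1_C$ with the relations
$$(h,L(z))1_C=(h,Q'(z))1_C\quad(h\in\mathfrak h),\qquad (e_\alpha t^k)1_C=0\quad(\alpha\in R_C\text{ or }k=p).$$
Compare the singular modules of [FR]. Grade $\mathcal F_C$ by giving $1_C$ the weight $-(p-1)\rho_C$. Put $\mathcal F=\bigoplus_C\mathcal F_C$, and write $\mathcal F_+,1_+$ for $C=C_+$.

For $\mathfrak g$-modules $X_1,\dots,X_n$, each weight space $M[\nu]$ of $M=X_1\otimes\dots\otimes X_n\otimes\mathcal F$ is a vector bundle of finite rank on $\mathbb B\times\mathrm{Conf}_n(\mathbb C)$. It carries the connection
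$$\nabla_a=\partial_{z_a}-G_a,\qquad G_a=L^{(a)}(z_a)+\hbar\sum_{b\ne a}\frac{\Omega_{ab}}{z_a-z_b},\qquad \nabla_\xi=\partial_\xi-\mathcal H_\xi+\langle\mathcal H_\xi\rangle .$$
Here $\xi=\sum_{k=1}^p\xi_kz^k$ is tangent to $\mathbb B$, and $\hbar\mathcal H_\xi$ is the symmetrization of the classical isomonodromy Hamiltonian. Section 2 gives the precise definitions. The $\nabla_a$ commute by the classical Yang–Baxter equation.

Let $\mathbb M(X)=X\otimes\mathcal F$ be the bundle on $\mathbb B$ obtained for $n=1$, $z_1=0$. Choose a base point $Q^0=u^0z^p/p$ with $-u^0\in C_+$. Let $\sigma_i$ be the following operator on the fibre at $Q^0$: apply the Tits lift $\dot s_i$, then transport from $s_iQ^0$ to $Q^0$ by a counterclockwise half-turn around $\alpha_i(u)=0$.

### 1.3 The algebra

A *$\mathcal B_p$-module* is a $P$-graded space with operators $x_{i,m}$, $m\in\mathbb Z$, of weight $(-1)^{m+1}\alpha_i$, satisfying the following relations.

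- **(B1)** For each $m$, the $x_{i,m}$ satisfy the $q$-Serre relations.
- **(B2)** For $1\le k\le 2p-2$,
$$x_{i,m}x_{j,m+k}=q^{(-1)^{k+1}(\alpha_i,\alpha_j)}x_{j,m+k}x_{i,m}+\frac{\delta_{ij}\delta_{k1}}{q_i^{-1}-q_i}.$$
- **(B3)** $x_{i,m+2p}=\mathsf G\,x_{i,m}\mathsf G^{-1}$, where $\mathsf G$ acts on weight $\nu$ by $q^{(\nu,\nu)}$.

These relations let one move generators with odd $m$ to the right of those with even $m$. The usual Verma module argument therefore shows that there is at most one simple graded module $\mathsf L_p(\lambda)$ generated by a vector $\mathsf v$ of weight $\lambda-(p-1)\rho$ that is killed by the odd generators.

Define substitutions, with $q_i$-divided powers:
$$T_i(x_{i,m})=x_{i,m-1},\qquad T_i(x_{j,m})=\sum_{r+s=-a_{ij}}(-q_i)^r\,x_{i,m}^{(r)}\,x_{j,m}\,x_{i,m}^{(s)}\quad(j\neq i).$$
This is a periodic version of the bosonic extension of [HL], with the braid symmetries of [KKOP].

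### 1.4 The result

**Theorem.** Let $\mathfrak g$ be simple, $p\ge2$ and $\hbar\notin\mathbb Q$.

**(A)** The connection $\nabla$ is flat and equivariant under the normalizer of $\mathfrak h$. It is holomorphically gauge equivalent to $\bigoplus_\lambda \mathrm{KZ}_\lambda\boxtimes\mathbb M(V_\lambda)$, where $\mathrm{KZ}_\lambda$ is the ordinary KZ connection on $\mathrm{Hom}_{\mathfrak g}(V_\lambda,X_1\otimes\dots\otimes X_n)$.

**(B)** At $Q^0$, suitably normalized Stokes multipliers $x_{i,m}$ of the equation $\Psi'=(L(z)+\hbar\Omega/z)\Psi$ make every $X\otimes\mathcal F_C$ a $\mathcal B_p$-module, naturally in $X$. Moreover
$$V_\lambda\otimes\mathcal F_+\cong\mathsf L_p(\lambda).$$

**(C)** For all $i,j,m$,
$$\sigma_i\,x_{j,m}\,\sigma_i^{-1}=T_i(x_{j,m}).$$
A positive pure braid $\gamma=\sigma_{i_1}\cdots\sigma_{i_l}$ acts on $\mathsf L_p(\lambda)$ by
$$\gamma(b\,\mathsf v)=\chi_\lambda(\gamma)\;T_{i_1}\cdots T_{i_l}(b)\,\mathsf v$$
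for every noncommutative polynomial $b$ in the $x_{j,m}$. Here $\chi_\lambda$ is the character that sends a meridian of the root $\alpha>0$ to $(-1)^{\langle\lambda,\alpha^\vee\rangle}q^{(\lambda,\alpha)}$.

Positive pure braids generate the pure braid group. The representation of the full braid group on $V_\lambda\otimes\mathcal F$ is induced from the one in (C), and $\mathrm{KZ}_\lambda$ has $R$-matrix monodromy. So the theorem determines the whole monodromy algebraically. In particular, the monodromy in the irregular times depends only on $q$ and is defined over $\mathbb Q(q)$.

The main new results are (B) and (C). In (A), the new point is the closed Weyl-equivariant formula; the existence of a flat connection is known from [Su]. The proof also shows that the Stokes multipliers are $\nabla$-horizontal, which answers Xu's question in this setting. We do not treat several irregular poles, non-regular leading terms or rational $\hbar$.

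Beyond standard Lie theory we use three published theorems, each stated where it is needed: the Feigin–Frenkel theorem, the splitting theorem for linear ODEs, and the Drinfeld–Kazhdan–Lusztig equivalence. Describing Stokes data by recessive solutions goes back to Sibuya. Section 5 adapts the Kazhdan–Lusztig construction of a fibre functor, and is guided by the decorated flags of Goncharov and Shen [GS].

## 2. Construction of the connection

Define $A_a$ by $(x,A_a)=\hbar x^{(a)}$, and expand at infinity:
$$\mathbf L(z)=L(z)+\sum_a\frac{A_a}{z-z_a}=\sum_{k\ge0}L_kz^{p-1-k},\qquad L_0=u.$$
For the moment let $\hbar$ be a variable. Let $\mathcal A_n$ be the algebra over $\mathcal O(\mathfrak h_{\rm reg})[\hbar,z_1,\dots,z_n]$ generated by the components of $L_1,\dots,L_{p-1},A_1,\dots,A_n$, with the relations coming from $\mathfrak j\oplus\mathfrak g^n$. It is graded by
$$\deg L_k=k,\qquad \deg A_a=\deg\hbar=p,\qquad\deg z_a=1.$$
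Symmetrization identifies $(\mathcal A_n/\hbar)[\hbar]$ with $\mathcal A_n$. For a generator $\ell$ we have $[\operatorname{sym}f,\ell]=\hbar\operatorname{sym}\{f,\ell\}$.

Write $L_\alpha=(e_{-\alpha},\mathbf L)$ and $L_{\alpha,k}=(e_{-\alpha},L_k)$. The only nonzero commutators of generators of total degree at most $p$ are $[L_{\alpha,k},L_{-\alpha,p-k}]=\hbar\alpha(u)$, for $0<k<p$. This gives the following rule.

**Ordering rule.** A monomial of degree at most $p$ equals its symmetrization, except that $L_{\alpha,k}L_{-\alpha,p-k}$ exceeds its symmetrization by $\frac12\hbar\alpha(u)$.

Over $\mathcal A_n/\hbar$, diagonalize $\mathbf L=\mathrm{Ad}_g\Lambda$, with $g=1+O(1/z)$ and $\mathfrak h$-valued $\Lambda=\sum\Lambda_kz^{p-1-k}$. Then $\deg\Lambda_k=k$, and perturbation theory gives
$$\delta\Lambda=(\mathrm{Ad}_g^{-1}\delta\mathbf L)_{\mathfrak h},\qquad \Lambda=\mathbf L_{\mathfrak h}+\sum_{\alpha>0}\frac{L_\alpha L_{-\alpha}}{\alpha(u)z^{p-1}}\,\alpha+\cdots.\tag{1}$$
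The omitted monomials are at least cubic, have weight zero and contain root components.

Let $\operatorname{res}$ denote the coefficient of $z^{-1}$, and let $(\ )_+$ denote the polynomial part. Set
$$H_\xi=\operatorname{res}(\xi,\Lambda),\qquad \mathcal H_\xi=\hbar^{-1}\operatorname{sym}H_\xi,\qquad N_\xi=(\mathrm{Ad}_g\xi)_+ .$$
The $H_\xi$ are the classical isomonodromy Hamiltonians in the form used in [BHH]. On the summand of $M$ containing $\mathcal F_C$, let $\langle\mathcal H_\xi\rangle$ be the eigenvalue on $1_C$ of the operator $\mathcal H_\xi$ for $n=0$.

**Lemma 1.** The $\operatorname{sym}\Lambda_k$ with $k<p$ are central. On $M[\nu]$,
$$\operatorname{sym}\Lambda(z)=Q'(z)+\hbar\nu/z+O(z^{-2}).$$

*Proof.* Up to degree $p$, the $A_a$ enter only through the term $\sum_a(A_a)_{\mathfrak h}$ of $\Lambda_p$. So we may take $n=0$.

For $\eta=O(1/z)$ put $\ell_\eta=-\operatorname{res}(\eta,L)$, so that $\{\ell_\eta,\ell_{\eta'}\}=\ell_{[\eta,\eta']}$. For $\xi=hz^{-k}$ with $k\ge0$, formula (1) gives
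$$\{(h,\Lambda_{p-k}),\ell_\eta\}=\operatorname{res}\big([\mathrm{Ad}_g\xi-N_\xi,\eta],L\big).$$
Since $\mathrm{Ad}_g\xi$ commutes with $L$, this is $0$ for $k>0$ and $\ell_{[h,\eta]}$ for $k=0$. It therefore suffices to check the formula on $1_C$.

A weight-zero product of commuting generators that contains a root component kills $1_C$. The remaining terms are $Q'$ and the quadratic part of $\Lambda_p$. By the ordering rule the latter acts by $-\hbar(p-1)\rho_C$. ∎

**Lemma 2.** $[\mathcal H_\xi,G_a]=0$.

*Proof.* The Feigin–Frenkel theorem [FF] gives a commutative subalgebra of $U(s^{-1}\mathfrak g[s^{-1}])$ that is stable under $\partial_s$. For each homogeneous invariant polynomial $I$, it contains an element of $s$-degree $-\deg I$ whose symbol is $I$ in the variables $\mathfrak gs^{-1}$. The quadratic one is the Segal–Sugawara element.

As in [FFT], apply the homomorphism
$$xs^{-k-1}\mapsto-\frac{1}{\hbar\, k!}\,\partial_z^k(x,\mathbf L(z)).$$
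We obtain rational functions of $z$ whose derivatives at a point all commute. Hence all their values commute. The residues of the quadratic one are multiples of the $G_a$. After multiplying by $(-\hbar)^{\deg I}$, their coefficients at infinity are homogeneous lifts to $\mathcal A_n$ of the coefficients of $I(\mathbf L)=I(\Lambda)$.

Because $u$ is regular, each $\Lambda_k$ is a polynomial over $\mathcal O(\mathfrak h_{\rm reg})$ in those coefficients. For $\xi=\xi_kz^k$, the function $H_\xi$ has degree $p+k\le2p$. So it has a lift
$$\operatorname{sym}H_\xi+\hbar\operatorname{sym}H'+\hbar^2c(u)$$
that commutes with all $G_a$.

The anti-automorphism that fixes the generators and sends $\hbar$ to $-\hbar$ fixes $\hbar G_a$ and every symmetrization. Averaging over it removes the middle term. The last term is central. ∎

Now add a point $z$ carrying a module $V$. Since $\deg H_\xi\le2p$, Taylor expansion using (1) shows that $\mathcal H_\xi$ increases by exactly
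$$\mathcal N_\xi(z)=\operatorname{sym}N_\xi(z)+\frac\hbar2\sum_{\alpha}\frac{\alpha(\xi_p)}{\alpha(u)}\,e_\alpha e_{-\alpha}.\tag{2}$$
Here the sum is over all roots and $\mathfrak g$ acts on $V$. In particular $\partial_{z_a}\mathcal H_\xi=N_\xi'(z_a)^{(a)}$. The coefficients of $N'_\xi$ have degree less than $p$, so they need no ordering and do not involve the $A_b$.

**Lemma 3.** The rule $\partial_\xi L=N_\xi'$ (the explicit derivative of [BHH]) defines a derivation of $\mathcal A_0$. It induces a connection on $\mathcal F_C$ with $\partial_\xi1_C=0$. Moreover $[\nabla_\xi,\nabla_a]=0$.

*Proof.* The relations of $\mathcal A_0$ are equivalent to $[G_1,G_2]=0$ for $n=2$. Differentiate $[\mathcal H_\xi,G_2]=0$ in $z_1$ and $[\mathcal H_\xi,G_1]=0$ in $z_2$, and subtract. The result is $[\partial_\xi G_1,G_2]+[G_1,\partial_\xi G_2]=0$. So $\partial_\xi$ is a derivation.

Next, $\mathrm{Ad}_g^{-1}N'_\xi=\xi'+[g^{-1}g',\xi]+O(z^{-2})$. By (1) this gives $\partial_\xi\Lambda_+=\xi'$. By Lemma 1, $\partial_\xi$ therefore lifts the vector field $\xi$ on $\mathbb B$.

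The sections of $\mathcal F_C$ form the quotient of $\mathcal A_0$ by the left ideal generated by the $L_{-\alpha,k}$ with $\alpha\in R_C$. Each $\partial_\xi L_{-\alpha,k}$ is a sum of products of commuting generators of total weight $\alpha$, so it lies in this ideal.

The last claim follows from Lemma 2 and $\partial_\xi G_a=\partial_{z_a}\mathcal H_\xi$. ∎

The normalizer of $\mathfrak h$ acts on $\mathcal F$ through its action on $\mathfrak j$, with $\dot w1_C=1_{wC}$. The whole construction is equivariant. Also, $\mathcal H_\xi$ is polynomial in the $z_a$, and on $z_a=z_b$ it restricts to the operator for $X_a\otimes X_b$. We prove $[\nabla_\xi,\nabla_{\xi'}]=0$ in Section 6.

## 3. Recessive solutions

We use two standard facts about linear ODEs.

**(L) Levinson's argument.** Consider $y'=(A_0\oplus A_1+B)y$ on $[r_0,\infty)$. Suppose that $A_0$ has a bounded propagator in both directions, $A_1$ has nonnegative Hermitian part, and $B$ is integrable. Given a solution of $y_0'=A_0y_0$, Volterra iteration from infinity gives a solution $y=y_0+O(\int_r^\infty\|B\|)$. It depends holomorphically on parameters. A solution that tends to $0$ is zero.

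**(S) Splitting** [Wa, Theorem 12.2]. Consider $y'=z^{p-1}A(z)y$ with $A$ holomorphic at infinity, and divide the eigenvalues of $A(\infty)$ into two disjoint groups. On any sector of opening at most $\pi/p$, the formal block diagonalization is the asymptotic expansion of a holomorphic one.

We often use the following consequence of (S). Along the positive ray, the solutions bounded by $\exp((a+o(1))z^p/p)$ form a space whose dimension is the number of eigenvalues of $A(\infty)$ with real part at most $a$.

Let the added point $z$ carry a simple module $V$. Its KZ equation is $\Psi'=\mathbf L(z)\Psi$ on $V\otimes M$. Call $\theta\in\mathbb R$ *good, with chamber $C$*, if $-\mathrm{Re}(ue^{\mathrm ip\theta})\in C$. Let $v\in V$ be a highest weight vector for $C$, of weight $\lambda$. Then $\mathrm{Re}\big((\mu-\lambda)(u)e^{\mathrm ip\theta}\big)>0$ for every other weight $\mu$ of $V$.

On $M[\nu]$ define the scalar
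$$\mathsf e(z)=e^{\lambda(Q(z))}\;z^{\hbar(\lambda,\nu-\rho_C)}\prod_{\alpha\in R_C}\big(-\alpha(u)z^p\big)^{\hbar(\lambda,\alpha)/2}.\tag{3}$$
On the ray $\arg z=\theta$ we take principal branches in the product. Let $v^*$ be the weight covector dual to $v$.

**Lemma 4.** There are unique formal series $y=v+O(1/z)$ and $d$, with coefficients in $V\otimes\mathrm{End}\,M$ and $\mathrm{End}\,M$, such that $\langle v^*,y\rangle=1$ and $\mathbf Ly-y'=yd$. They satisfy
$$d=\mathsf e'/\mathsf e+O(z^{-2}),\qquad \langle v^*,\mathcal N_\xi y\rangle=\partial_\xi\log\mathsf e+O(1/z).$$

*Proof.* The recursion has a unique solution because $u-\lambda(u)$ is invertible on $\ker v^*$. The term $y'$ does not affect its first $p$ steps. Hence these steps give homogeneous noncommutative polynomials of degree at most $p$. Their commutative images are the coefficients of the normalized eigenvector $gv$ and of the eigenvalue $\lambda(\Lambda)$.

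By the ordering rule, only quadratic terms of degree $p$ need correction. The linear part of $y$ is
$$\sum_{\alpha\in R_C}\frac{L_{-\alpha}}{\alpha(u)z^{p-1}}\,e_{-\alpha}v.$$
So the quadratic part of $d=\langle v^*,\mathbf Ly\rangle$ is $\sum_{R_C}(\lambda,\alpha)L_\alpha L_{-\alpha}/(\alpha(u)z^{p-1})$. Its correction is $\hbar(p-1)(\lambda,\rho_C)/z$. With Lemma 1 this gives the first formula.

The commutative image of $\langle v^*,\mathcal N_\xi y\rangle$ is $\lambda(\xi)+O(1/z)$. The linear part of $\mathrm{Ad}_g(\xi_pz^p)$ is $\sum_\alpha\frac{\alpha(\xi_p)}{\alpha(u)}zL_\alpha e_\alpha$. So the ordering correction is $p-1$ times
$$\frac\hbar2\sum_{\alpha\in R_C}(\lambda,\alpha)\frac{\alpha(\xi_p)}{\alpha(u)}.$$
The last term of (2) contributes this quantity once more. Since $\partial_\xi u=p\xi_p$, the second formula follows. ∎

**Lemma 5.** Let $\theta$ be good.

1. There is a unique solution $Y_\theta(z):M[\nu]\to V\otimes M$ with $Y_\theta/\mathsf e\to v\otimes1$ on the ray $\theta$. It is holomorphic in $(Q,z_a,\hbar)$, and the convergence is locally uniform. Every solution of size $O(z^N\mathsf e)$ on the ray is $Y_\theta\mathsf n$ for a unique $\mathsf n$.
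2. The same asymptotics hold for $|\arg z-\theta|<\pi/p$.
3. Let $v_-$ and $\mathsf e_-$ be the vector and a branch of the scalar (3) for the chamber $-C$. On the ray $\theta$, every solution has the form $\mathsf e_-\,(v_-\otimes\varpi(\Psi)+o(1))$. The linear map $\varpi$ is holomorphic in $\hbar$.
4. $Y_\theta$ intertwines the operators $\nabla_a$ and $\nabla_\xi$ for $n$ and $n+1$ points.

*Proof.* Truncate the formal block diagonalization so that the error is $O(z^{-2})$, and divide by $\mathsf e$. By Lemma 4, (L) applies and gives $Y_\theta$. The last claim of (1) is the dimension count from (S).

On any sector of opening $\pi/p$ containing the ray, (S) gives a solution $\mathsf e\,\tilde y\,\tau$ with $\tilde y\sim y$ and $\tau\to1$. By uniqueness it equals $Y_\theta$. This proves (2).

For (3), apply (S) to the block of $v_-$. The map $\varpi$ is the pairing with the recessive solution of the adjoint equation, so it is holomorphic by (L).

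For (4), the operator $Z=\nabla Y_\theta-Y_\theta\nabla$ solves the $z$-equation, by Lemma 3. Cauchy estimates show that the $n$-point covariant derivatives of $Y_\theta/\mathsf e$ tend to $0$. Thus $Z/\mathsf e\to0$ for $\nabla_a$. For $\nabla_\xi$ we get
$$Z/\mathsf e=(\partial_\xi\log\mathsf e-\mathcal N_\xi)\,\tilde y\,\tau+o(1).$$
This has polynomial growth, and its $v$-component tends to $0$ by Lemma 4. In both cases (1) gives $Z=0$. ∎

## 4. Products of recessive solutions

### 4.1 Regularization

**Lemma 6.** There is an entire gauge transformation $\Gamma(z_1,\dots,z_n)$, with $\Gamma(0)=1$, that turns the $\nabla_a$ into the ordinary KZ operators and $\nabla_\xi$ into its value at $z_1=\dots=z_n=0$.

*Proof.* The radial equation is Fuchsian at the origin, with residue $\hbar\Omega_{\rm tot}=\hbar\sum_{a<b}\Omega_{ab}$. It is non-resonant, since $\Omega_{\rm tot}$ has rational eigenvalues. Let $\Gamma$ be its Frobenius series. Its terms are homogeneous polynomials, and it is entire because the radial equation has no other finite singularity.

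After the gauge transformation, the part $B_k$ of the connection form that is homogeneous of degree $k$ satisfies $kB_k=\hbar[\Omega_{\rm tot},B_k]$. So $B_k=0$ for $k\ne0$. ∎

A finite sum $\sum_\omega s^{\hbar\omega}y_\omega(s)$, with distinct rational $\omega$ and holomorphic $y_\omega$, has the *regularized value* $\sum y_\omega(0)$. Regularizing at $z=0$ identifies the solutions of $\Psi'=(L+\hbar\Omega/z)\Psi$ on $V\otimes\mathbb M(X)$ with $\mathbb M(V\otimes X)$. So $Y_\theta$ defines an injective map
$$\psi_\theta:\mathbb M(X)\to\mathbb M(V\otimes X).$$
It is natural in $X$. By Lemma 5(4) it is horizontal over the part of $\mathbb B$ where $\theta$ is good.

Give $\mathfrak g$-modules the KZ associator and the braiding $c=\mathrm{flip}\circ q^\Omega$. We suppress associators from the notation. Let $\mathcal E(V)$ be the span of the homogeneous natural transformations $\mathbb M(-)\to\mathbb M(V\otimes-)$, and write $|\mathsf a|$ for the weight of $\mathsf a$. Morphisms $\phi:V\to V'$ act on these spaces. Composition gives an associative product $\mathcal E(V)\times\mathcal E(V')\to\mathcal E(V\otimes V')$.

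Place $V,V',X$ at $z,w,0$, and let $\Psi(w)$ be a solution on $V'\otimes\mathbb M(X)$. Then $Y_\theta(z;w)\Psi(w)$ solves the two-point system. Regularizing at $w=0$ and then at $z=0$ gives $\psi_\theta\Psi$. By Lemma 6 and the definition of the associator, the corresponding solution on $(V\otimes V')\otimes\mathbb M(X)$ is
$$(\psi_\theta\Psi)(w)=\operatorname{reg}_{z=w}Y_\theta(z;w)\Psi(w),\qquad\arg(z-w)=\arg w=\theta.\tag{4}$$

On each weight space, all these operators are holomorphic in $\hbar$ outside a closed discrete subset of $\mathbb C$ contained in $\mathbb Q$. Hence **it suffices to prove identities and proportionalities between them for $\hbar\in\mathrm i\mathbb R$.**

### 4.2 Two estimates

**Lemma 7.** Let $\hbar\in\mathrm i\mathbb R$, $\arg z=\theta$ and $|w|\le|z|$. Put $\delta=|z|^{p-1}|z-w|$. Uniformly for large $|z|$ and $\delta$,
$$Y_\theta(z;w)=\mathsf e(z)\Big(v\otimes1+O\Big(\frac1\delta+\frac{\log|z|}{|z|}\Big)\Big)(1-w/z)^{\hbar\lambda^{(2)}},$$
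where $\lambda^{(2)}$ is $\lambda\in\mathfrak h$ acting on $V'$.

*Proof.* Use the blocks given by $\mathbb Cv$ and $\ker v^*$. Apply the truncated block diagonalization for the equation without the point $w$. The extra term of the equation becomes $\hbar(\Omega_{12}+O(1/z))/(z-w)$.

Next apply the gauge transformation $1+K/(z^{p-1}(z-w))$. Here $K$ is the constant off-diagonal matrix with $[u^{(1)},K]=-\hbar\Omega_{12}^{\rm off}$. The equation is now block diagonal up to an error
$$B=O\big(|z|^{-1}|z-w|^{-1}+|z|^{1-p}|z-w|^{-2}\big).$$
For $z'$ further along the ray we have $|z'-w|^2\ge|z-w|^2+|z'-z|^2$. So $\int_{|z|}^\infty\|B\|$ satisfies the stated bound.

After division by $\mathsf e$, the first block is $\hbar\lambda^{(2)}\big(\frac1{z-w}-\frac1z\big)$. Its solution $(1-w/z)^{\hbar\lambda^{(2)}}$ is bounded with bounded inverse, because $\hbar$ is imaginary. In the variable $|z|$, the second block is
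$$|z|^{p-1}\big(e^{\mathrm ip\theta}(u-\lambda(u))+O(1/|z|+1/\delta)\big),$$
which has positive Hermitian part. Now apply (L). ∎

**Lemma 8 (fusion).** Let $\hbar\in\mathrm i\mathbb R$. Fix simple modules $V',V''$, a morphism $\phi:V\otimes V'\to V''$, a vector $v'\in V'[\mu]$ and $b\in\mathbb R$. There are $v''\in V''[\lambda+\mu]$ and $b'\in\mathbb R$ with the following property. For every $X$ and $\mathsf n\in\mathbb M(X)[\nu]$, if a solution of weight $\mu+\nu$ satisfies
$$\Psi(w)=e^{\mu(Q)}w^{\hbar((\mu,\nu)+b)}(v'\otimes\mathsf n+o(1))$$
on the ray $\theta$, then on that ray
$$\phi(\psi_\theta\Psi)(w)=e^{(\lambda+\mu)(Q)}w^{\hbar((\lambda+\mu,\nu)+b')}(v''\otimes\mathsf n+o(1)).$$

*Proof.* Put $w=re^{\mathrm i\theta}$ and $z=w(1+sr^{-p})$. As $r\to\infty$, the $z$-equation keeps its residue at $s=0$ and converges locally uniformly to
$$\partial_sZ=(e^{\mathrm ip\theta}u^{(1)}+\hbar\Omega_{12}/s)Z.$$
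As in Lemma 7, this equation has a unique solution $Z_\infty(s)\in V\otimes V'$ asymptotic to $\exp(se^{\mathrm ip\theta}\lambda(u))\,s^{\hbar(\lambda,\mu)}\,v\otimes v'$.

Let $Z_r(s)$ be $Y_\theta(z;w)\Psi(w)$ divided by $\mathsf e(w)\,e^{\mu(Q(w))}w^{\hbar((\mu,\nu)+b)}r^{-p\hbar(\lambda,\mu)}$. By Lemma 7, $Z_r(s)$ is bounded in $r$ for fixed large $s$. Every subsequential limit has the asymptotics of $Z_\infty\otimes\mathsf n$, with relative error $O(1/s)$. Hence $Z_r\to Z_\infty\otimes\mathsf n$.

By non-resonance, the regularized values at $s=0$ converge too. Passing from $s$ to $z-w$ multiplies them by $(e^{\mathrm i\theta}r^{1-p})^{-\hbar\Omega_{12}}$, and $\phi\circ\Omega_{12}$ is a rational multiple of $\phi$. Now use (4). ∎

When we compare two such expansions, the exponents $b'$ may differ by a real number $\beta$. We then let $r\to\infty$ along a sequence with $r^{\hbar\beta}=1$.

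### 4.3 The basic relations

From now on let $-u\in C_+$. The sector $|p\theta-m\pi|<\pi/2$ consists of good rays with chamber $(-1)^mC_+$. It gives an element $\psi_{m,\lambda}\in\mathcal E(V_\lambda)$ of weight $w_0^m\lambda$. To define it we use a fixed highest vector for even $m$ and a fixed lowest vector for odd $m$.

Let $\Theta\in\mathcal E(\mathbb C)$ act on $\mathbb M(X)[\nu]$ by $q^{(\nu,\nu)-\mathrm{Cas}_X}$.

**Proposition 9.**

- **(P1)** $\psi_{m,\lambda}\psi_{m,\mu}$ is the image of $\psi_{m,\lambda+\mu}$ under an embedding $V_{\lambda+\mu}\to V_\lambda\otimes V_\mu$.
- **(P2)** If $\mathsf a=\psi_{m,\lambda}$ and $\mathsf b=\psi_{k,\mu}$ with $m\le k\le m+2p$, then $c(\mathsf b\mathsf a)=q^{(|\mathsf a|,|\mathsf b|)}\mathsf a\mathsf b$.
- **(P3)** For a nonzero pairing $\mathrm{ev}:V_\lambda\otimes V_{\lambda^*}\to\mathbb C$, the operator $\mathrm{ev}(\psi_{m,\lambda}\psi_{m-1,\lambda^*})$ is a nonzero scalar.
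- **(P4)** $\psi_{m+2p,\lambda}=\Theta\,\psi_{m,\lambda}\Theta^{-1}$.

*Proof.* (P1) Apply Lemma 8 to each simple quotient of $V_\lambda\otimes V_\mu$. For a quotient other than $V_{\lambda+\mu}$, the result decays faster than any nonzero solution, so it vanishes. For $V_{\lambda+\mu}$ it is a constant multiple of $\psi_{m,\lambda+\mu}$, by Lemma 5(1). The constant is nonzero for every $\hbar$, because the $\psi$'s are injective.

(P2) Choose rays $\theta<\theta'<\theta+2\pi$ in the two sectors, and put $l=(|\mathsf a|,|\mathsf b|)$. Consider the two-point solutions
$$Z_1=Y_\theta(z;w)Y_{\theta'}(w),\qquad Z_2=Y_{\theta'}(w;z)Y_\theta(z).$$
Let $|z|=|w|\to\infty$. By Lemma 7 their leading terms agree, apart from the factors $z^{\hbar l}(1-w/z)^{\hbar l}$ and $w^{\hbar l}(1-z/w)^{\hbar l}$. The second factor is $q^l$ times the first.

Apply (S) to the radial equation. It shows that the image of $Z_1$ contains all solutions of this size. Hence $Z_2=q^lZ_1$.

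Continue this identity through the region $0<\arg w-\arg z<2\pi$ towards $z=w$. There the branches prescribed by (4) satisfy $\arg(w-z)=\arg(z-w)+\pi$. Taking regularized values gives (P2).

(P3) Choose a ray in sector $m$ at distance less than $\pi/p$ from sector $m-1$. Apply Lemma 8 with $\phi=\mathrm{ev}$ to the expansion in Lemma 5(3). A solution for the trivial module is constant. So $\mathrm{ev}\circ\psi_{m,\lambda}=\kappa\varpi$ on every $\mathbb M(V_{\lambda^*}\otimes X)$, with a single scalar $\kappa$. By Lemma 5(2), $\varpi\psi_{m-1,\lambda^*}=1$ for a suitable branch of $\mathsf e_-$.

Suppose $\kappa=0$ for some irrational $\hbar$. Take $X=V_\lambda\otimes X'$ and precompose with the coevaluation. Naturality and rigidity give $\psi_{m,\lambda}=0$, which is false.

(P4) By (3),
$$\psi_{\theta+2\pi}=q^{-2\Omega}\,\psi_\theta\; q^{2(|\psi_\theta|,\nu-\rho_C)}\quad\text{on }\mathbb M(X)[\nu].\tag{5}$$
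Now use $2\Omega=\mathrm{Cas}_{V\otimes X}-\mathrm{Cas}_V-\mathrm{Cas}_X$. ∎

## 5. The Stokes algebra

We use the Drinfeld–Kazhdan–Lusztig theorem [KL; NT]. It says that for $\hbar\notin\mathbb Q$, the braided category above is equivalent to the category of finite-dimensional type 1 modules over $U_q\mathfrak g$, with $V_\lambda$ corresponding to $V_\lambda$. From now on we work in the latter category, with the conventions
$$\Delta E_i=E_i\otimes K_i+1\otimes E_i,\qquad\Delta F_i=F_i\otimes1+K_i^{-1}\otimes F_i,$$
$$c=\mathrm{flip}\circ q^{\Omega_{\mathfrak h}}\Big(1+\sum_i(q_i-q_i^{-1})E_i\otimes F_i+\cdots\Big).$$
For weight vectors $x,y$, we write $(x,y)$ for the pairing of their weights.

Keep the $\psi_{m,\omega_i}$. Rescale the other $\psi_{m,\lambda}$ so that the embedding in (P1) is $v_{\lambda+\mu}\mapsto v_\lambda\otimes v_\mu$. This is consistent by (P2) with $k=m$.

Define a second product by
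$$\mathsf a*\mathsf b=q^{-(|\mathsf a|,|\mathsf b|)}c(\mathsf b\mathsf a).$$
It is associative by the braid relation. Property (P2) says that $\psi_m*\psi_k=\psi_m\psi_k$ for $m\le k\le m+2p$. By the hexagon axiom, the relation $\mathsf a*\mathsf b=\mathsf a\mathsf b$ is preserved by taking products, and by applying morphisms, in either argument.

**Lemma 10 (frames).** There are natural linear maps $\Phi_m,\bar\Phi_m:V\to\mathcal E(V)$ with the following properties.

1. $\Phi_m(x)\Phi_m(y)=\Phi_m(x\otimes y)$ and $\bar\Phi_m(x)*\bar\Phi_m(y)=\bar\Phi_m(x\otimes y)$.
2. Both send $v_\lambda$ to $\psi_{m,\lambda}$. They send a lowest vector of $V_\lambda$ to nonzero multiples of $\psi_{m-1,\lambda}$ and $\psi_{m+1,\lambda}$ respectively. Both change weights by $w_0^m$.
3. $\bar\Phi_m(V)=\Phi_{m+1}(V)$ is the span of all $\phi(\psi_{m,\lambda}\psi_{m+1,\mu})$.
4. The map $V\otimes\mathbb M(X)\to\mathbb M(V\otimes X)$, $x\otimes\mathsf n\mapsto\Phi_m(x)\mathsf n$, is bijective.

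*Proof.* If $v=\phi(v_\lambda)$ is a highest weight vector in any module, put $\psi(v)=\phi(\psi_{m,\lambda})$. Choose lowest vectors $\bar v_\lambda\in V_\lambda$ with $\bar v_{\lambda+\mu}\mapsto\bar v_\lambda\otimes\bar v_\mu$. For $\bar v=\phi(\bar v_\lambda)$, put $\psi^-(\bar v)=\phi(\psi_{m-1,\lambda})$. Both $\psi$ and $\psi^-$ are multiplicative. By (P3) we can scale the $\bar v_{\omega_i}$, in a unique way, so that
$$\mathrm{ev}\big(\psi(v_{\omega_{i^*}})\psi^-(\bar v_{\omega_i})\big)=\mathrm{ev}(v_{\omega_{i^*}}\otimes\bar v_{\omega_i}).$$

The vector $v_\lambda\otimes\bar v_\mu$ generates $V_\lambda\otimes V_\mu$. So evaluation on it embeds $\mathrm{Hom}(V_\lambda\otimes V_\mu,V)$ in $V[\lambda+w_0\mu]$. For sufficiently dominant $\lambda,\mu$ the dimensions agree. Thus every weight vector has the form $x=\phi(v\otimes\bar v)$, and we set
$$\Phi_m(x)=\phi\big(\psi(v)\psi^-(\bar v)\big).$$
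For given $\lambda,\mu$ this is unambiguous. Inserting $v_{\omega_{i^*}}\otimes\bar v_{\omega_i}$ in the middle and contracting it shows that the result does not depend on $\lambda,\mu$.

By (P2), $\psi^-(\bar v)\psi(v)=q^{-(v,\bar v)}c(\psi(v)\psi^-(\bar v))$. The vectors satisfy the same identity, $\bar v\otimes v=q^{-(v,\bar v)}c(v\otimes\bar v)$. This gives multiplicativity.

The pair $(\psi_m,\psi_{m+1})$ satisfies the same hypotheses for the product $*$, and this gives $\bar\Phi_m$. Parts (2) and (3) follow from the construction and (P2).

For $x^*\in V^*$ we have $\mathrm{ev}(\Phi_m(x^*)\Phi_m(x))=x^*(x)$. So the map in (4) is injective. The corresponding weight spaces have equal finite dimensions, so it is bijective. ∎

By (4), every element of $\mathcal E(V)$ is uniquely $\sum_k\Phi_m(y_k)\mathsf a_k$, where the $y_k$ form a basis of $V$ and $\mathsf a_k\in\mathcal E(\mathbb C)$. So $\Phi_m$ and $\bar\Phi_m$ are fundamental solutions attached to the two edges of sector $m$. The Stokes matrix is the transition matrix between them. The *Stokes multipliers* are its simple-root entries, defined next.

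**Lemma 11.** There is $f_{j,m}\in\mathcal E(\mathbb C)$, of weight $-w_0^m\alpha_j$, with
$$\Phi_m(F_jv_{\omega_j})-\bar\Phi_m(F_jv_{\omega_j})=(q_j-q_j^{-1})\,\psi_{m,\omega_j}f_{j,m}.\tag{6}$$
For every vector $x$ of every module,
$$f_{j,m}\Phi_m(x)=\Phi_m(F_jx)+\Phi_m(K_j^{-1}x)f_{j,m},\qquad f_{j,m}\bar\Phi_m(x)=\bar\Phi_m(F_jx)+\bar\Phi_m(K_jx)f_{j,m}.\tag{7}$$

*Proof.* Drop the index $m$. Put $v=v_{\omega_j}$, $y=F_jv$, $\psi=\Phi(v)$ and $\epsilon=q_j-q_j^{-1}$. By (P2),
$$\Phi(x)*\bar\Phi(x')=\Phi(x)\bar\Phi(x')\quad\text{for all }x,x'.\tag{8}$$
In particular $\psi\bar\Phi(x)=\bar\Phi(v\otimes x)$.

Let $\Pi=1-q^{-(v,v)}c$. Then $\Pi(v\otimes y)$ is a highest weight vector, so $\Phi$ and $\bar\Phi$ agree on it. Hence $\Pi\big(\psi(\Phi(y)-\bar\Phi(y))\big)=0$. Expand $\Phi(y)-\bar\Phi(y)=\sum\Phi(y_k)\mathsf a_k$ in a weight basis containing $v$. The vectors $\Pi(v\otimes y_k)$ with $y_k\ne v$ are linearly independent, so their coefficients $\mathsf a_k$ vanish. This proves (6).

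The formula for $c$ gives
$$q^{(x,y)}c^{-1}(x\otimes y)=y\otimes x-\epsilon\,v\otimes F_jx,\qquad q^{(x,v)}c^{-1}(x\otimes v)=v\otimes x.$$
By (8), $\bar\Phi(y)\Phi(x)=q^{(x,y)}c^{-1}(\Phi(x)\bar\Phi(y))$. Substituting $\bar\Phi(y)=\Phi(y)-\epsilon\psi f_j$ gives
$$\psi f_j\Phi(x)=\psi\Phi(F_jx)+\psi\Phi(K_j^{-1}x)f_j.$$
Similarly, substitute $\Phi(y)=\bar\Phi(y)+\epsilon\psi f_j$ in $\Phi(y)\bar\Phi(x)=\Phi(y)*\bar\Phi(x)$. This gives
$$\bar\Phi(y\otimes x-\epsilon\,v\otimes F_jx)+\epsilon\psi f_j\bar\Phi(x)=\bar\Phi(y\otimes x)+\epsilon\psi\bar\Phi(K_jx)f_j.$$
Cancel the injective map $\psi$ in both identities. ∎

Let $U_m$ be the algebra generated by the $f_{j,m}$, and let $U_m^>$ be the span of its nonempty monomials. Induction from highest weight vectors, using (7), gives
$$\bar\Phi_m(x)-\Phi_m(x)\in\Phi_m(V)U_m^>\,\cap\,\bar\Phi_m(V)U_m^>.\tag{9}$$
For $x=F_j^rv_\lambda$, only powers of $f_{j,m}$ occur.

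Put $i_m=i$ for even $m$ and $i_m=i^*$ for odd $m$.

**Proposition 12.** There are nonzero multiples $x_{i,m}$ of $f_{i_m,m}$, with $x_{i,0}=f_{i,0}$, that satisfy (B1)–(B3).

*Proof.* (B1) A Serre element $S$, of weight $-\beta$, is skew-primitive for both rules $F_j\mapsto F_j\otimes1+K_j^{\mp1}\otimes F_j$. So the two formulas (7) give
$$S(f)\psi_{m,\lambda}=q^{-(\beta,\lambda)}\psi_{m,\lambda}S(f)=q^{(\beta,\lambda)}\psi_{m,\lambda}S(f).$$
Taking $\lambda=\rho$ shows that $S(f)=0$.

(B2) Let $f=f_{i,m}$ and $D(\mathsf a)=f\mathsf a-q^{(|f|,|\mathsf a|)}\mathsf af$. This is a twisted derivation that commutes with morphisms. By (7), $D\Phi_m(x)=\Phi_m(F_ix)$.

Let $m-2p<k<m$. By (P2) and (6), the relation $\psi_k*\mathsf a=\psi_k\mathsf a$ holds for both $\mathsf a=\psi_{m,\omega_i}$ and $\mathsf a=\psi_{m,\omega_i}f$. Comparing the two gives $D\psi_k=0$.

Now apply $D$ to (6) at level $k$. For $m-2p+2\le k\le m-2$, it kills $\psi_{k-1},\psi_k,\psi_{k+1}$. Hence $Df_{j,k}=0$.

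For $k=m-1$, it kills $\Phi_{m-1}(V)$, since $p\ge2$. By Lemma 10(3) and weights, $\bar\Phi_{m-1}(F_jv_{\omega_j})$ is a nonzero multiple of $\Phi_m(E_{j^*}\bar v_{\omega_j})$. So $D$ sends it to $\delta_{ij^*}$ times a nonzero multiple of $\psi_{m-1,\omega_j}$. Thus $Df_{j,m-1}$ is $\delta_{ij^*}$ times a nonzero scalar. Rescaling recursively from $m=0$ gives (B2).

(B3) By (P4), $x_{i,m+2p}=\gamma_{i,m}\mathsf Gx_{i,m}\mathsf G^{-1}$ for some scalars $\gamma_{i,m}$. Relation (B2) gives $\gamma_{i,m}\gamma_{i,m+1}=1$. So it suffices to show that $\gamma=\gamma_{i,0}$ equals 1.

Put $y_k=x_{i,2k}1_+$. Then $y_p=\gamma q_i^{2p}y_0$. The vectors $y_0,\dots,y_{p-1}$ lie in a weight space of $\mathcal F_+$ of dimension $p-1$. So there is a nontrivial relation $\sum_{k<p} c_ky_k=0$.

Applying $x_{i,2k+1}$ for $0\le k\le p-2$ gives $c_{k+1}=q_i^{-2}c_k$. Now replace $y_0$ by $\gamma^{-1}q_i^{-2p}y_p$ and apply $x_{i,2p-1}$. This gives $\gamma^{-1}q_i^{-2p}c_0=q_i^{-2}c_{p-1}$. Hence $\gamma=1$. ∎

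## 6. Simplicity and flatness

**Proposition 13.** $M=V_\lambda\otimes\mathcal F_+$ is a simple graded $\mathcal B_p$-module.

*Proof.* Put $\nu_0=-(p-1)\rho$. Let $M'\subset M$ be a graded submodule. Suppose that $\mathsf n\in M[\nu]\setminus M'$ is sent into $M'$ by all odd generators. We claim that $\nu=\lambda+\nu_0$.

Fix a dominant weight $\mu$. By (9), the space $\tilde M=\Phi_m(V_\mu)M'$ is independent of $m$. By (P4) it is stable under $\Theta$, and hence under $q^{2\Omega}$. By Lemma 10(4) it does not contain $\psi_{0,\mu}\mathsf n$.

Apply (9) to the lowest vector of $V_\mu$ for $m=1,3,\dots,2p-1$. We get
$$\psi_{2p,\mu}\mathsf n\equiv k_\mu\,\psi_{0,\mu}\mathsf n\pmod{\tilde M},$$
where $k_\mu$ depends only on $\mu$. The case $\lambda=0$, $\mathsf n=1_+$, $M'=0$ together with (5) shows that $k_\mu=q^{2(\mu,\nu_0-\rho)}$. By (5) again, $q^{2(\mu,\nu-\nu_0)}$ is an eigenvalue of $q^{2\Omega}$ on $V_\mu\otimes V_\lambda$.

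Since $\hbar$ is irrational, this means that
$$2(\mu,\nu-\nu_0)=2(\mu,\beta)+|\beta+\rho|^2-|\lambda+\rho|^2$$
for some weight $\beta$ of $V_\lambda$. Finitely many affine hyperplanes cannot cover the dominant weights. So for some $\beta$ the equation holds identically in $\mu$. Then $\beta=\nu-\nu_0$ and $|\beta+\rho|=|\lambda+\rho|$, which forces $\beta=\lambda$. This proves the claim.

Apply the claim with $M'=0$ to a vector of maximal weight in a nonzero graded submodule. It shows that the submodule contains $v_\lambda\otimes1_+$. Apply it next to a weight vector of maximal weight outside a proper graded submodule. It shows that such a submodule does not contain $v_\lambda\otimes1_+$. ∎

This proves (B).

*Proof of (A).* By Lemmas 3 and 6, only the flatness of $\mathbb M(V_\lambda)$ remains. At a point with $-u\in C_+$, the curvature $[\nabla_\xi,\nabla_{\xi'}]$ lies in $\mathcal E(\mathbb C)$. It commutes with the $\psi_m$, since they are horizontal. By (6) it commutes with the $x_{i,m}$.

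The curvature kills the horizontal vector $1_+$. So it kills the top vector $\psi_{0,\lambda}1_+$, and by Proposition 13 it vanishes on $V_\lambda\otimes\mathcal F_+$. The points with $-u\in C_+$ are Zariski dense in $\mathbb B$. Equivariance handles the other $\mathcal F_C$. ∎

## 7. Crossing a wall

Fix $i$. A prime now denotes conjugation by $\sigma_i$. This is an automorphism of $\mathcal E$ that acts on weights by $s_i$. So the primed objects satisfy all the identities of Section 5.

**Lemma 14.** There are scalars $\kappa_m\ne0$ such that
$$\psi'_{m,\lambda}=\kappa_m^{\,l}\,\Phi_m\big(F_{i_m}^{(l)}v_\lambda\big),\qquad l=\langle\lambda,\alpha_{i_m}^\vee\rangle .$$

*Proof.* Both sides are multiplicative in $\lambda$, so we may take $\lambda$ fundamental. We write the proof for $m=0$. For other $m$, rotate all rays by $m\pi/p$.

Choose $b$ in the relative interior of the $i$-th wall of $C_+$, and a small $\varepsilon>0$. Let $Q^*$ have $-u=b-\mathrm i\varepsilon\alpha_i$. Take the half-turn to be the broken line from $s_iQ^0$ through $Q^*$ to $Q^0$.

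At $Q^*$, the rays
$$p\theta_-=-5\pi/8,\qquad p\theta'=-\pi/8,\qquad p\theta_+=\pi/8$$
have chambers $-C_+$, $s_iC_+$ and $C_+$. By convexity, $\theta_\pm$ stay good on $[Q^*,Q^0]$, and $\theta'$ stays good on $[s_iQ^0,Q^*]$. So after transport to $Q^*$, the operators $\psi_{-1},\psi'_0,\psi_0$ are the recessive solutions on these three rays. By Lemma 5(2), each keeps its asymptotics on all three rays.

For $j\ne i$, the solutions $\psi'_{0,\omega_j}$ and $\psi_{0,\omega_j}$ have the same leading term. So they are equal.

Let $\omega=\omega_i$, and let $\mathsf a=\phi(\psi_{0,\lambda}\psi_{-1,\mu})\in\mathcal E(V_\omega)$ have weight $s_i\omega$. We claim that $\mathsf a\in\mathbb C\psi'_{0,\omega}$. This can be read as a statement about $\mathfrak g$-modules, so we may take $\hbar$ imaginary.

Lemma 8 gives an expansion of $\mathsf a\mathsf n$ of size $O(e^{s_i\omega(Q)})$ on $\theta_+$. Exchanging the two factors by (P2) gives the same bound on $\theta_-$. Every weight of $V_\omega$ other than $\omega$ and $s_i\omega$ lies strictly below $s_i\omega$. So the dimension count from (S) on $\theta_+$ gives
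$$\mathsf a\mathsf n=\psi_{0,\omega}\mathsf n_1+\psi'_{0,\omega}\mathsf n_2.$$
On $\theta_-$ a nonzero first term would violate the bound, so $\mathsf n_1=0$. Comparing leading terms on $\theta_+$ shows that $\mathsf n_2$ is a fixed multiple of $\mathsf n$. This proves the claim. Apply it to $\mathsf a=\Phi_0(F_iv_\omega)\ne0$. ∎

**Proposition 15.** There is $\zeta_i\neq0$ such that $x'_{j,m}=\zeta_i^{-(-1)^ma_{ij}}\,T_i(x_{j,m})$ for all $j,m$.

*Proof.* First take $m=0$. Write $\Phi=\Phi_0$, $f_j=x_{j,0}$, $e=x_{i,-1}$ and $\kappa=\kappa_0$.

By Lemma 14, Lemma 10(3) and (9),
$$\psi'_{-1}\in\Phi(V)\mathbb C[e],\qquad\psi'_0\in\Phi(V),\qquad\psi'_1\in\Phi(V)U_0.$$
The primed frames are built from $\psi'_0\psi'_{-1}$ and $\psi'_0\psi'_1$. Hence
$$\Phi'(V)\subset\Phi(V)\mathbb C[e],\qquad\bar\Phi'(V)\subset\Phi(V)U_0.\tag{10}$$

Fix $j$ and put $v=v_{\omega_j}$. Let $\phi:V_{\omega_j}\otimes V_{\omega_j}\to V_{2\omega_j-\alpha_j}$ be the morphism that sends $v\otimes F_jv$ to the highest vector $v''$. Then $\phi(F_jv\otimes v)=-q_j^{-1}v''$ and $\phi(F_jv\otimes F_jv)=0$. Multiplicativity of $\Phi'$ gives
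$$\phi\big(\Phi'(v)\Phi'(F_jv)\big)=\psi'_{0,2\omega_j-\alpha_j}.\tag{11}$$

*Step 1: $j=i$.* Here $\Phi'(v)=\kappa\Phi(F_iv)$. The elements $\Phi'(F_iv)$ and $\bar\Phi'(F_iv)$ have weight $\omega_i$. By (10), both lie in $\mathbb C\Phi(v)+\mathbb C\Phi(F_iv)e$. The primed version of (6) therefore gives $f'_i=te$ for a scalar $t$.

Apply the second formula in (7), at level $-1$, to a lowest vector. It gives $e\Phi(v)=q_i^{-1}\Phi(v)e$. Together with (B2) and $\Phi(F_iv)=f_i\Phi(v)-q_i^{-1}\Phi(v)f_i$, this yields
$$e\Phi(F_iv)=q_i\Phi(F_iv)e-q_i^{-1}\Phi(v).$$
So the primed version of (7) gives
$$\Phi'(F_iv)=t\kappa\big((q_i-q_i^{-1})\Phi(F_iv)e-q_i^{-1}\Phi(v)\big).$$
The left side of (11) is then $t\kappa^2q_i^{-2}\Phi(v'')$. The right side is $\Phi(v'')$, by Lemma 14. Put $\zeta_i=-\kappa/q_i$. We obtain
$$f_i'=\zeta_i^{-2}\,x_{i,-1}.$$

*Step 2: $j\ne i$.* Put $k=-a_{ij}$. Here $\Phi'(v)=\Phi(v)$. The weight $\omega_j-\alpha_j-k\alpha_i$ has multiplicity one and ends its $\alpha_i$-string. So (10) gives $\Phi'(F_jv)=t\,\Phi(F_i^{(k)}F_jv)$ for a scalar $t$. By (11) and Lemma 14, $t=\kappa^k$.

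By (6) and (10), $f'_j$ lies in $U_0$. Its weight then forces $f'_j=\sum_{r=0}^kc_r\,f_i^{(r)}f_jf_i^{(k-r)}$ for some scalars $c_r$. The primed version of (7) reads
$$f'_j\Phi(v)-q_j^{-1}\Phi(v)f'_j=\kappa^k\,\Phi(F_i^{(k)}F_jv).$$
Use (7) and $\Delta F_i^{(r)}=\sum_{a+b=r}q_i^{ab}F_i^{(a)}K_i^{-b}\otimes F_i^{(b)}$. The left side becomes
$$\sum_{N=0}^k\Big(\sum_{b=0}^Nc_{k-N+b}\,q_i^{-Nb}\begin{bmatrix}N\\ b\end{bmatrix}_i\Big)\,\Phi\big(F_i^{(k-N)}F_jv\big)f_i^{(N)}.$$
We have $f_i^N\ne0$, as one sees by applying (7) to $v_{N\omega_i}$. So $c_k=\kappa^k$, and the inner sums vanish for $N\ge1$.

This system is triangular. By the identity $\sum_b(-1)^bq_i^{(1-N)b}\begin{bmatrix}N\\ b\end{bmatrix}_i=0$, its solution is $c_r=\kappa^k(-q_i)^{r-k}$. Thus
$$f'_j=\zeta_i^{\,k}\,T_i(x_{j,0}).$$

*Step 3: all $m$.* The same arguments at level $m$ give $x'_{j,m}=t_{j,m}T_i(x_{j,m})$ for some scalars $t_{j,m}$. It remains to show that $t_{j,m}t_{j,m+1}=1$. For $j=i$ this follows from (B2).

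For $j\ne i$, let $\mathbf 1$ be the one of the vectors $1_{\pm C_+}$ that is killed by all generators of level $m$. Put
$$y_l=\sum_{r+s=l}(-1)^rq_i^{r(k-l+1)}\,x_{i,m+1}^{(r)}\,x_{j,m+1}\,x_{i,m+1}^{(s)}\,\mathbf 1 .$$
For $1\le l\le k$, relation (B2) gives $x_{i,m}y_l=[k-l+1]_i\,y_{l-1}$ and $x_{j,m}y_l=0$. Hence
$$T_i(x_{j,m})T_i(x_{j,m+1})\mathbf 1=T_i(x_{j,m})y_k=x_{j,m}y_0=\frac{\mathbf 1}{q_j^{-1}-q_j}.$$
The primed generators satisfy (B2), and $x'_{j,m}\mathbf 1=0$. So $x'_{j,m}x'_{j,m+1}\mathbf 1$ has the same value. Therefore $t_{j,m}t_{j,m+1}=1$. ∎

*Proof of (C).* Replace each $x_{j,m}$ by $\zeta_j^{(-1)^m}x_{j,m}$. This preserves (B1)–(B3), and it removes the scalar in Proposition 15 for all $i$ at once. So $\sigma_ix_{j,m}\sigma_i^{-1}=T_i(x_{j,m})$.

It remains to find the action of pure braids on the top vector. Apply Lemma 5(4) to $1_+$ and use (3). It shows that
$$\prod_{\alpha>0}(-\alpha(u))^{\hbar(\lambda,\alpha)/2}\;v_\lambda\otimes1_+$$
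is horizontal. A meridian of $\alpha$ multiplies this section by $q^{(\lambda,\alpha)}$. The image $\alpha^\vee(-1)$ of the meridian in the Tits group contributes the sign. This gives $\chi_\lambda$ and completes the proof of the Theorem. ∎

**Example.** Take $\mathfrak g=\mathfrak{sl}_2$, $p=2$, $n=0$ and $Q=uz^2/2$. Write $L=uz+\beta e_\alpha+\gamma e_{-\alpha}$. For $\xi=Q$ one finds $\partial_\xi\beta=\beta/2$ and $H_\xi=-\beta^2\gamma^2/(2\alpha(u)^2)$. So
$$\alpha(u)^{-N/2-\hbar N(N+1)/2}\,\beta^N1_+$$
is horizontal, with monodromy $(-1)^Nq^{-N(N+1)}$. On the algebraic side, $x_0\mathsf v=-q^{-2}x_2\mathsf v$ and $x_0x_2=q^{-2}x_2x_0$. Hence
$$T^2(x_2^N)\mathsf v=x_0^N\mathsf v=(-1)^Nq^{-N(N+1)}x_2^N\mathsf v,$$
in agreement with (C).
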